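\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\git}{/\!\!/}
\newcommand{\red}{/\!\!/\!\!/}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\begin{center}
{\bf Isolated symplectic singularities with trivial local fundamental group and a torus of logarithmic rank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.2cm}

\begin{abstract}
Namikawa obtained isolated symplectic singularities with trivial local fundamental group by reducing a vector space by $\CC^*$. We prove a converse. If an isolated symplectic singularity of dimension $2n\ge 4$ has trivial local fundamental group and a symplectic torus of rank at least $4\log_2 n$, then it is one of Namikawa's examples or one of four reductions by $SL_2$.

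MSC2020: 14B05, 14L30, 53C25, 53C26, 53D20
\end{abstract}

\section{Introduction}

Beauville \cite{Be} asked which isolated symplectic singularities have trivial local fundamental group. For a long time the only known examples were minimal nilpotent orbit closures. New ones were found in dimension $4$ in \cite{BBFJLS}. Namikawa \cite{Na} then found infinitely many in every even dimension $\ge 4$, and three more series appeared in \cite{BLSS} and \cite{HKLS}. We show that Namikawa's construction is complete, with at most four exceptions in each dimension, under a weak symmetry assumption.

Let $V$ be a symplectic representation of a reductive group $G$ with moment map $\mu$, and put $V\red G:=\mu^{-1}(0)\git G$. A vector is {\em null} if its orbit closure contains $0$. For pairwise coprime positive integers $\mathbf{a}=(a_0,\dots,a_n)$, Namikawa's example is
$$Y(\mathbf{a},0):=\CC^{2n+2}\red\CC^*,$$
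where the weights are $\pm a_0,\dots,\pm a_n$. For $k=1,3,5,7$, following \cite{HKLS}, put
$$Z(n,k):=\bigl((\CC^2)^{\oplus l}\oplus S^k\CC^2\bigr)\red SL_2,\qquad 2l+k+1=2n+6.$$
All these varieties have dimension $2n$, and $Z(n,1)$ is the minimal orbit closure of $\mathfrak{so}_{n+3}$.

By a theorem of Odaka \cite{Od}, which builds on \cite{NO} and \cite{XZ}, every symplectic singularity is analytically isomorphic to the vertex of a conical symplectic variety whose regular locus is a hyperk\"ahler cone. We identify a singularity with this variety $(X,\omega)$. Let $r(X)$ be the largest dimension of a torus of automorphisms of $(X,\omega)$ commuting with the conical action. If $\dim X=2n$, then $r(X)\le n$.

\begin{Thm}\label{main}
Let $X$ be an isolated symplectic singularity of dimension $2n\ge4$ with $\pi_1(X_{reg})=1$. If
$$r(X)\ge 4\log_2 n,$$
then $X$ is isomorphic, as a conical symplectic variety, to some $Y(\mathbf{a},0)$ or to one of the four $Z(n,k)$.
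\end{Thm}

\begin{Cor}\label{cor}
Let $n\ge47$. Among the singularities satisfying these assumptions, the non-$\QQ$-factorial ones are exactly the $Y(\mathbf{a},0)$, and there are exactly four $\QQ$-factorial ones.
\end{Cor}

{\em Proof}. The $Y(\mathbf{a},0)$ satisfy the assumptions, with $r=n$, and are not $\QQ$-factorial \cite{Na}. For $Z(n,k)$, the positive weights of $V$ are pairwise coprime. So a semisimple element $g\ne1$ fixes at most one pair of weight vectors, and $\mu^{-1}(0)\cap V^g$ is null. Hence $SL_2$ acts freely on the non-null part of $\mu^{-1}(0)$. The null part is swept out by a quadric in the sum of the positive weight spaces, so it has dimension $\le n+3$. Thus $\mu^{-1}(0)$ is a complete intersection of dimension $2n+3$, smooth outside codimension $n$. It is factorial by Grothendieck's theorem, and its non-null part is simply connected as in [\cite{Na}, Lemma 10]. Therefore $Z(n,k)$ is a factorial isolated symplectic singularity with trivial local fundamental group. Its functions of degree $2$ form $\mathfrak{so}_{n+3}$, $\mathfrak{so}_{n+1}$, $\mathfrak{so}_n$, $\mathfrak{so}_{n-1}$ respectively. These are distinct, and have rank $\ge4\log_2n$ when $n\ge47$. $\square$
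\vspace{0.2cm}

The case $r(X)=n$ of Theorem \ref{main} is known, and we will use it. Bielawski \cite{Bi} proved that a compact simply connected $3$-Sasakian manifold of dimension $4n-1$ with an $n$-torus of automorphisms is a toral reduction of a sphere. Boyer, Galicki and Mann \cite{BGM} proved that for $n\ge5$ such a reduction is a sphere or a reduction by a circle. Its cone is then $\CC^{2n}$ or some $Y(\mathbf{a},0)$. For cones over smooth twistor spaces, tori of rank about $n/2$ were treated in \cite{F2} and \cite{ORSW}. Our induction over fixed loci is modelled on the work of Wilking \cite{W} on positive curvature, where logarithmic bounds appear in the work of Kennard \cite{Ke}.

The proof runs as follows. Sections 2 and 3 show that a splitting of the normal bundle of a fixed locus produces new symmetries of $X$. For a maximal torus, this forces fixed loci of small codimension to meet transversally. In Section 4 we recover the group $\CC^*$ or $SL_2$ as the holonomy group of their normal bundles.

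\section{Hyperk\"ahler cones}

By a {\em cone} we mean $X=X^\circ\cup\{0\}$, where $X^\circ$ is the metric cone over a compact connected $3$-Sasakian manifold $S$ of dimension $4n-1$. We write $n(X)=n$, and call $X$ simply connected if $S$ is. We recall some standard facts (cf. \cite{BG}).

The group $\pi_1(S)$ is finite, and $\HH^*$ acts on $X^\circ$ by homotheties. The subgroup $\CC^*$ makes $X=\mathrm{Spec}\,R$ a conical symplectic variety with $wt(\omega)=2$, and $R_2$ is the complexified Lie algebra of the compact automorphism group of $S$. The quotient $\PP(X):=X^\circ/\CC^*$ is a K\"ahler--Einstein Fano orbifold. Each orbit map $\HH^*=\CC^2-\{0\}\to X^\circ$ is holomorphic and gives a {\em twistor line} $\PP^1\to\PP(X)$. The {\em degree} of a sheaf on $\PP(X)$ is its degree on these lines. Put $h:=c_1(\OO(1))$; all topological cohomology has rational coefficients. Since $h^2$ comes from $S/SU(2)$, the class of a twistor line is a positive multiple of $h^{2n-2}$.

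An {\em instanton} is a Hermitian bundle $W$ on $X^\circ$ with a unitary connection whose curvature has type $(1,1)$ for all the complex structures and vanishes on the Euler field. Then $\HH^*$ acts on $W$ by parallel transport. Put $H^i(W)_k:=H^i(\PP(X),W(k))$. On $\PP(X)$ the bundle $W$ is Hermitian--Einstein and trivial along twistor lines. Hence $H^0(W)_k=0$ for $k<0$, and $H^0(W)_0$ consists of the parallel sections. In particular, any $\CC^*$-invariant direct summand of $W$ is parallel.

A {\em subcone} is a connected closed $\HH^*$-stable hyperk\"ahler submanifold $F\subset X^\circ$. Put $m(F):=n(X)-n(F)$. The normal bundle $N$ of $F$ is an instanton. An element of $R_d$ vanishing to order $i$ along $F$ has its {\em leading term} in $H^0(S^iN^*)_{d-i}$; in particular $i\le d$. Whenever we speak of sections, coherent cohomology, holonomy or splittings of a bundle on $F$, we pull it back to the universal cover $\tilde F$. Tori are replaced by finite covers when necessary.

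\begin{Lem}\label{ext}
Let $X$ be simply connected. Let $F\to X^\circ$ be a $\CC^*$-equivariant immersion of a connected complex manifold through which some orbit map factors. Then every homogeneous section of a $\CC^*$-equivariant vector bundle on $X^\circ$, defined on the formal neighborhood of $F$, extends to $X^\circ$.
\end{Lem}

{\em Proof}. The bundle is a subbundle of a sum of $\OO(d)$'s, so it suffices to treat a formal function $f$ of degree $d$. Suppose the orbit map of $x$ factors through $F$. Then $\Phi(y)(q):=f(qy)$ is a formal power series in $y$ at $x$, whose coefficients are polynomials of degree $d$ in $q\in\CC^2$. For each $q$ it satisfies $\bar\partial_q\Phi(\cdot)(q)=0$, where $\bar\partial_q$ belongs to the complex structure pulled back by $q$.

This is a linear system with real analytic coefficients. A nonzero complex covector has type $(1,0)$ for at most one of the complex structures, so the symbol is injective at every nonzero complex covector. The corresponding $\mathcal{D}$-module is therefore a flat vector bundle. Thus $\Phi$ converges and extends to $X^\circ$. The function $\Phi(\cdot)(1)$ is holomorphic and has the same Taylor series as $f$ at $x$. By analytic continuation it has degree $d$ and agrees with $f$ along $F$. $\square$
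\vspace{0.2cm}

For smooth twistor spaces, part (1) of the next lemma goes back to Hitchin \cite{Hi} and to Nagatomo and Nitta (cf. \cite{NN}).

\begin{Lem}\label{van}
Let $W$ be an instanton on a cone with $n\ge2$.

(1) $H^1(W)_k=0$ for $k\le-2$.

(2) Restriction to a subcone $F$ with $n(F)\ge2$ is injective on $H^1(W)_{-1}$.
\end{Lem}

{\em Proof}. (1) Restricting a class to the twistor lines gives an $\HH^*$-equivariant section $\Phi$ of $W\otimes H^1(\PP^1,\OO(k))$ on $X^\circ$. Its components are homogeneous of degree $k$. Under $SU(2)$ they have type $S^{-k-2}\CC^2$, where the Casimir operator equals $k(k+2)$. In terms of a \v{C}ech cocycle $f$ near a line, each component is a contour integral of the translates $y\mapsto q^{-1}f(qy)$. Holomorphic sections of $W$ are killed by $\nabla^*\nabla$, hence so is $\Phi$. Separating variables and integrating over $S$, we get
$$k(k+4n-2)\Vert\Phi\Vert^2=\Vert\nabla^S\Phi\Vert^2\ge k(k+2)\Vert\Phi\Vert^2,$$
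where the last term is the contribution of the $SU(2)$-directions. So $\Phi=0$.

We can now solve $\bar\partial$ uniquely along each line, and represent the class by a closed $(0,1)$-form that vanishes on the tangent spaces of the lines. Along a line, such a form is a holomorphic section of $W(k)\otimes\OO(1)^{\oplus(2n-2)}$. Hence it is zero.

(2) We may assume that $X$ is simply connected. Let $0\to W(-1)\to W'\to\OO\to0$ split on $F$. The obstructions to extending the splitting formally lie in $H^1(W|_F\otimes S^iN^*)_{-1-i}$, $i\ge1$. They vanish by (1). Now apply Lemma \ref{ext} to $W'$. $\square$
\vspace{0.2cm}

The proof of (2) below follows Mumford's derivation of Kodaira vanishing from Bogomolov's inequality.

\begin{Lem}\label{bog}
Let $X$ be a simply connected cone with $n\ge3$.

(1) $H^1(X^\circ,L)=0$ for every algebraic line bundle $L$.

(2) Let $W$ be an instanton with $\ch_2(W)=q+ch^2$ on $\PP(X)$, where $c\ge0$ and $q$ is a sum of products of divisor classes of degree $0$. Then $H^1(W)_{-1}=0$.
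\end{Lem}

{\em Proof}. (1) By \cite{BCHM} there is a small projective modification $X'\to X$ on which $L$ is $\QQ$-Cartier and relatively ample. On $X'$ the sheaf $L$ is Cohen--Macaulay, and $H^1(X',L)=0$ by Kawamata--Viehweg vanishing. The fibre over $0$ meets each symplectic leaf of $X'$ \cite{Ka} in an isotropic subset. Indeed, the form on the leaf has weight $2$, while $\CC^*$ acts trivially on the holomorphic forms of a projective manifold. So the fibre has codimension $\ge n\ge3$, and (1) follows.

(2) Let $P\to X^\circ$ be the universal torsor. The Cox ring $\Gamma(P,\OO)$ is finitely generated \cite{BCHM}, and the degree gives it a positive grading. By (1) we have $H^1(P,\OO)=0$, so the complement of $P$ in the spectrum of this ring has codimension $\ge3$. The Picard group of $P/\CC^*$ is generated by $\OO(1)$, and classes of degree $0$ pull back to zero. A Harder--Narasimhan filtration is invariant under the structure group of $P$. Hence semistable bundles on $\PP(X)$ remain semistable on $P/\CC^*$.

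Take a finite cover of the Proj of the Cox ring which removes the orbifold structure, and in it a general complete intersection surface $\Sigma$ of high degree. Then $\Sigma$ maps into $P/\CC^*$. By the restriction theorem and Bogomolov's inequality \cite{HL}, each of the finitely many semistable bundles $E$ below satisfies
$$2\,\mathrm{rk}(E)\,\ch_2(E)\cdot\Sigma\le c_1(E)^2\cdot\Sigma.$$
The irreducible summands of $W$ are stable of degree $0$. As $\ch_2(W)\cdot\Sigma\ge0$, each of them has $\ch_2\cdot\Sigma=0$. So we may assume that $W$ is stable with $\ch_2(W)\cdot\Sigma=0$.

An extension $0\to W\to W'\to\OO(1)\to0$ violates the inequality. Hence $W'$ has a proper saturated subsheaf $A$ of degree $\ge1$. Then $A\not\subset W$, and $A\cap W$ has degree $\ge0$ and rank $<\mathrm{rk}\,W$. So $A\cap W=0$, and $A\to\OO(1)$ is an isomorphism. The extension splits. $\square$
\vspace{0.2cm}

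The next lemma is Fang's connectedness theorem \cite{F1}, transferred to the link.

\begin{Lem}\label{lef}
Two subcones $F$, $F'$ with $m(F)+m(F')<n$ meet. The map $H^i(X^\circ)\to H^i(F)$ is bijective for $i<n-2m(F)$, and the same holds in equivariant cohomology.
\end{Lem}

{\em Proof}. The links of $F$ and $F'$ are totally geodesic in $S$. Let $\gamma$ be a nonconstant geodesic between them, orthogonal at both ends. Along $\gamma$, the orthogonal complement of the quaternionic span of $\dot\gamma$ and the Euler field is parallel, of quaternionic rank $n-2$. Its parallel sections tangent to $F$ and $F'$ at the ends form a quaternionic space of dimension $\ge p:=n-m(F)-m(F')$.

For a unit section $v$, the sectional curvatures of $S$ on the planes spanned by $\dot\gamma$ and $v,Iv,Jv,Kv$ add up to $4$, because the corresponding sum on a hyperk\"ahler manifold is zero. So the second variation of energy is nonnegative on no quaternionic line. A real subspace of codimension $<p$ contains such a line, so $\gamma$ has index $\ge p$. If $p>0$, then $\gamma$ is not minimizing, which proves the first assertion. For $F=F'$, Morse theory on the space of paths with both ends on the link of $F$ shows that $(X^\circ,F)$ is $p$-connected. $\square$

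\section{Torus actions}

Let $T$ be the complexification of a compact torus acting on a cone $X$ by automorphisms, and put $\hat T:=T\times\CC^*$. For a point $x$ and a $T$-stable subcone $F$, let $T_x$, $\hat T_x$ and $T_F$ be the identity components of the pointwise stabilizers. The {\em rank} of $F$ is $\dim T/T_F$. A {\em flat} is a connected component of the fixed locus in $X^\circ$ of a subtorus. A {\em wall} of a flat $F$ is a flat in $F$ whose rank is smaller by one.

The flats through $x$ correspond to the subspaces spanned by weights of $T_x$ on the tangent space $\Theta_x$. So, for flats $F'\subsetneq F$, the torus $T_{F'}$ is generated by the $T_D$, where $D$ runs over the walls of $F$ containing $F'$. If the ranks differ by two, the normal bundle of $F'$ in $F$ is the direct sum of its normal bundles in these walls.

\begin{Lem}\label{sym}
Let $X$ be simply connected and $T$ a maximal torus. Let $F$ be a $T$-stable subcone with $n(F)\ge2$, whose symplectic normal bundle splits $\hat T$-equivariantly as $N=\bigoplus_{a=1}^p(E_a\oplus E_a^*)$ with $E_a\ne0$. If $H^1(S^3N^*)_{-1}=0$, then $p\le\dim T_F$. The vanishing holds if $n(F)\ge3$ and all $E_a$ are line bundles.
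\end{Lem}

{\em Proof}. The pairing on $E_a\oplus E_a^*$ is a $T$-invariant element of $H^0(S^2N^*)_0$. The obstructions to extending it to a formal function of degree $2$ lie in $H^1(S^iN^*)_{2-i}$, $i\ge3$. By Lemmas \ref{van} and \ref{ext}, it is the leading term of some $f_a\in R_2^T=\mathrm{Lie}\,T$. The $f_a$ are linearly independent and their Hamiltonian vector fields vanish on $F$. The last assertion is Lemma \ref{bog}(1). $\square$
\vspace{0.2cm}

{\bf Variation of quotients}. For a rational character $\theta\ne0$ of $T/T_{X^\circ}$, let $X_\theta:=X^{\theta-ss}\git T$. Let $\Gamma(\theta,\theta')$ be the closure of the image of $X^{\theta-ss}\cap X^{\theta'-ss}$ in $X_\theta\times X_{\theta'}$.

If $B$ is a component of $\PP(X)^T$, then $T$ acts on its rays by a rational character $\theta_B$. The element $j\in\HH^*$ sends $B$ to a component $jB$ with character $-\theta_B$. If $\theta_B\ne0$, there is a finite map $B\to X_{\theta_B}$ with $\CC^*$-fixed image. Fix a general one-parameter subgroup $\lambda$ of $T$, and call $\theta_B(\lambda)$ the {\em height} of $B$.

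Suppose that the $\lambda$-orbit of $[y]\in\PP(X)$ joins $b\in B$ of positive height to $b'\in B'$ of negative height. Then $y$ is semistable for $\theta_B$ and $\theta_{B'}$. As $t\to0$, the images of $ty$ in the two quotients tend to those of $b$ and $b'$. So $(b,b')$ maps into $\Gamma(\theta_B,\theta_{B'})$.

\begin{Claim}\label{graph}
Let $B$ have positive height. Then $B\times jB$ maps into $\Gamma(\theta_B,-\theta_B)$. Unless $B$ is the highest component, some $\lambda$-orbit joins $jB$ to a component higher than $B$.
\end{Claim}

{\em Proof}. Let $a$ be the height. The twistor line $C$ through $b\in B$ is an orbit closure joining $b$ to $jb$. Its normal bundle is a sum of copies of $\OO(1)$, each with weight $u-a$ at $b$ and $u+a$ at $jb$ for some $u$. Let $A^+$ be the cell of points with upper limit in $B$, and $A^-$ the cell of points with lower limit in $jB$.

Along $C$, the cell $A^+$ is tangent to the summands with $u\le a$, and $A^-$ to those with $u\ge-a$. The summands with $u=a$ and $u=-a$ give the tangent spaces of $B$ and $jB$. So the cells meet transversally along $C$, and $A^+\cap A^-\to B\times jB$ is dominant. If $B$ is not highest, then some $u>a$. Thus $A^-$ has points near $C$ outside $A^+$, and their upper limits are higher than $B$. $\square$
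\vspace{0.2cm}

If a one-parameter subgroup $\rho$ acts trivially on $F$, then $H^*_{\hat T}(F)=H^*_{\hat T/\rho}(F)[t]$. Write $\partial_\rho$ for the derivation $\partial/\partial t$. These derivations commute with each other and with restriction. Call a class in $H^*_{\hat T}(X^\circ)$ {\em weightless} if its restriction to each wall $F$ is killed by all $\partial_\rho$ with $\rho\subset T_F$. The same then holds on every proper flat.

\begin{Lem}\label{weightless}
If $X$ has rank $\ge2$, then every weightless class $\alpha\in H^{2k}_{\hat T}(X^\circ)$, $k=1,2$, is a multiple of $h^k$.
\end{Lem}

{\em Proof}. The module $H^*_{\hat T}(X^\circ)=H^*_T(\PP(X))$ is free over $H^*(BT)$ \cite{Ki}, and $h^k\ne0$ on $\PP(X)$. So it suffices to prove the assertion for all general subtori of rank $2$. We assume that $\dim T=2$.

First, $\alpha$ descends to $H^*_{\CC^*}(X_\theta)$ for each $\theta\ne0$. Indeed, let $T_c$ be the compact torus. Then $X^{\theta-ss}$ retracts equivariantly to a level set $K$ of the real moment map, and $K/T_c=X_\theta$. The set $K'\subset K$ of points with infinite stabilizer is a disjoint union of closed subsets of walls. So $\alpha|_{K'}$ descends to $K'/T_c$. Since
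$$H^*_{T_c\times S^1}(K,K')=H^*_{S^1}(K/T_c,K'/T_c),$$
the long exact sequences show that $\alpha$ descends.

For general $\theta'$ the descent is unique. If $\theta'$ is near $\theta$, it is the pull-back along $X_{\theta'}\to X_\theta$. The circle of directions $\theta$ is connected. Hence all the descents have the same pull-back to the closure of the image of the general points of $X$ in the product of the finitely many $X_\theta$. This closure maps properly onto each $\Gamma(\theta,\theta')$.

Let $B$ have positive height. By Claim \ref{graph}, the classes $\alpha|_B\in H^*(B)[h]$ and $\alpha|_{jB}\in H^*(jB)[h]$ agree on a $\CC^*$-fixed projective variety mapping onto $B\times jB$. Therefore both equal $c_Bh^k$ for a number $c_B$. By the second part of Claim \ref{graph} and descending induction on the height, all $c_B$ equal one number $c$.

Thus $\alpha-ch^k$ vanishes on the components of nonzero height. Suppose that it is nonzero, and take a highest component $B$ on which it does not vanish. Its restriction to $B$ is divisible by the equivariant Euler class of the upward normal bundle \cite{Ki}, which has positive rank. But $T$ acts trivially on the rays of $B$, so this restriction does not involve the equivariant parameters of $T$. This is a contradiction. $\square$

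\begin{Cor}\label{flat}
Let $E$ be a $T$-equivariant instanton on a simply connected cone of rank $\ge2$. If $T_F$ acts trivially on $E|_F$ for every wall $F$, then $E$ is flat. If each $T_F$ acts by scalars, then $E$ is a sum of equivariant line bundles.
\end{Cor}

{\em Proof}. In the first case $\ch_2(E)=ch^2$ equivariantly. At a fixed point of nonzero height, $2\ch_2(E)$ is the sum of the squares of the weights. So $c\ge0$. By Chern--Weil theory, $\ch_2(E)\cdot h^{2n-3}$ is a negative multiple of the squared $L^2$-norm of the curvature. Hence $E$ is flat. In the second case apply this to $\mathrm{End}\,E$. $\square$
\vspace{0.2cm}

{\bf Transversality of walls}. From now on $X$ is simply connected and $T$ is a maximal torus, of dimension $r$.

\begin{Lem}\label{toric}
Assume that $r\ge4$.

(1) Let $F$ be a wall of $X$. If each wall of $F$ lies in exactly two walls of $X$, then $m(F)=1$.

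(2) If $m(F)=1$ for all walls $F$ of $X$, then $r=n$.
\end{Lem}

{\em Proof}. (1) Let $F'$ be a wall of $F$, and let $D$ be the other wall of $X$ containing it. Along $F'$, the normal bundle of $F$ is the normal bundle of $F'$ in $D$, on which $T_D$ acts trivially. So $T_{F'}=T_FT_D$ acts by scalars on each $T_F$-weight bundle. Apply Corollary \ref{flat} and Lemma \ref{sym}.

(2) At every point $y$, the nonzero weights of $T_y$ on $\Theta_y$ are $\pm e_1,\dots,\pm e_s$ for a rational basis $e_1,\dots,e_s$, each with multiplicity one. By Luna's slice theorem, $X_{\theta'}\to X_\theta$ is bijective for $\theta'$ near $\theta$. So all $X_\theta$ coincide and $\Gamma(\theta,-\theta)$ is the diagonal. By Claim \ref{graph}, the highest component is a point $[x]$.

The weights of $\hat T_x$ on $\Theta_x$ are therefore
$$0,\quad 2h,\quad e_i,\quad 2h-e_i\quad(1\le i\le r-1),\quad c_kh\quad(1\le k\le2n-2r),$$
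where $h,e_1,\dots,e_{r-1}$ is a rational basis and $0<c_k<2$. Take a one-parameter subgroup of $\hat T_x$ on which the $e_i$ vanish. Its elements preserving $\omega$ form a finite subgroup of $T_c\times\{\pm1\}$. Let $F$ be the fixed component of this subgroup through $x$. It is a $T$-stable subcone with $n(F)=r$ and $T_F=1$.

For $y\in F$, all nonzero weights of $T_y$ must be tangent to $F$. So the normal bundle of $F$ is flat by Corollary \ref{flat}. Lemma \ref{sym} gives $n-r\le0$. $\square$
\vspace{0.2cm}

Call a wall $D$ of $X$ {\em small} if $m(D)<n/6$, and {\em large} otherwise. The following is the key step.

\begin{Lem}\label{small}
Assume that $n\ge13$. Let $F$ be a small wall or a component of the intersection of two small walls. Suppose that $F$ contains a flat $Y$ of rank $\ge3$ such that

(*) each wall of $Y$ lies in a small wall of $X$ which does not contain $Y$.

\noindent Then the distinct weights of $T_F$ on the normal bundle $N$ of $F$ form, up to sign, a rational basis. In particular, in the case of two walls, they are transversal along $F$ and no other wall contains $F$.
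\end{Lem}

{\em Proof}. Put $\alpha:=\ch_2(N)$. The class $\ch_2(S^3N^*)$ is a positive multiple of $\alpha$. By Lemmas \ref{sym}, \ref{van}(2) and \ref{bog}(2), it suffices to show that $\alpha|_Y=q+ch^2$ with $q$ and $c\ge0$ as in Lemma \ref{bog}.

{\em Step 1}. Let $m_0\ge2$ be the largest integer $<n/6$, and let $A$ be the part of $H^*_{\hat T}(X^\circ)$ of degree $\le2m_0$. We have $2m_0<n-4m_0$. Applying Lemma \ref{lef} one wall at a time, we identify $A$ with the same part of the cohomology of any component of an intersection of at most three small walls. In particular $\alpha\in A$, and each small wall $D$ gives a derivation $\partial_D$ of $A$. These commute, since any two small walls meet.

Take a point $x\in Y$ whose ray is $T$-stable but not pointwise fixed. The equivariant cohomology of this ray is the polynomial ring on $\mathrm{Lie}\,\hat T_x$. Introduce a variable $s_D$ for each small wall and put
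$$\phi(a):=\Bigl(\exp\Bigl(\sum_Ds_D\partial_D\Bigr)a\Bigr)\Big\vert_{\CC^*x}\qquad(a\in A).$$
This map takes values in a polynomial ring, and it is multiplicative in degrees $\le2m_0$.

Let $E$ be a $T_F$-weight bundle in $N$. Its rank is $\le m_0$, so its monic equivariant Chern polynomial $P(z)$ has coefficients in $A$. Each small wall $D$ meets $F$. Decomposing $E$ there by $T_D$-weights, we get $P=\prod_wP_w$ with $\partial_DP_w=w\,\partial_zP_w$. Thus $\phi(P_w)$ is invariant under the translations generated by $\partial/\partial s_D-w\,\partial_z$, and so are its irreducible factors. It follows that each irreducible factor of $\phi(P)$ has the form
$$Q(z,s)=Q\Bigl(z+\sum_Dw_Ds_D,\,0\Bigr).$$
At $s=0$ the roots of $\phi(P)$ are, up to sign, the weights of $E_x$. Hence $\phi(P)$ is a product of rational linear forms. We conclude that $2\phi(\alpha)$ is a sum of squares of such forms.

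{\em Step 2}. Let $L\subset H^2_{\hat T}(Y)$ be the space of classes of degree $0$ on twistor lines. We use an index $i$ for each member of a basis of one-parameter subgroups of $T_Y$, and for each wall of $Y$. For a wall we choose a small wall $D$ as in (*) and put $\partial_i:=\partial_D$; the torus of the wall is then $T_YT_D$.

Each index gives a functional $\ell_i$ on $L$, namely $\partial_i$ applied on $Y$ or on the wall. It also gives a class $\beta_i:=(\partial_i\alpha)|_Y$. On $Y$ or on the wall, $\beta_i$ is a combination of first Chern classes of instantons, so $\beta_i\in L$. The derivations commute, so $\ell_i(\beta_k)=\ell_k(\beta_i)$.

A class in $L$ killed by all $\ell_i$ is weightless, hence zero by Lemma \ref{weightless}. So the $\ell_i$ span $L^*$. By the symmetry above, there is a quadratic form $q\in S^2L$ whose derivative in the direction $\ell_i$ is $\beta_i$ for all $i$. Then $\alpha|_Y-q$ is weightless, and Lemma \ref{weightless} gives $\alpha|_Y=q+ch^2$.

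{\em Step 3}. An element $\nu\in\mathrm{Lie}\,\hat T_x$ gives a functional $\ell_\nu$ on $L$ by evaluation. By Step 1, for rational $\nu$ and $s_i$,
$$0\le\alpha(\nu)+\sum s_i\beta_i(\nu)+\frac12\sum s_is_k\ell_i(\beta_k)=q\Bigl(\ell_\nu+\sum s_i\ell_i\Bigr)+c\,h(\nu)^2,$$
where the sums are over the walls of $Y$. Take $\nu$ with $h(\nu)=1$. Changing $\nu$ by an element of $\mathrm{Lie}\,T_Y$ and choosing the $s_i$, we can make the argument of $q$ vanish. Hence $c\ge0$. $\square$

\section{Proof of the theorem}

Call a cone {\em standard} if it is isomorphic to $\CC^{2n}$, $Y(\mathbf{a},0)$ or $Z(n,k)$ as a conical symplectic variety. We prove by induction on $n$ that a simply connected cone with $n\ge2$ and $r\ge4\log_2n$ is standard. As $r\le n$, the assumption forces $n\ge16$. If $r=n$, then $X$ is standard by \cite{Bi} and \cite{BGM}. So we assume that $r<n$; then $r\ge17$ and $n\ge18$.

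If all walls were small, Lemma \ref{small} would apply to every flat of rank $r-2$, with $Y$ equal to that flat. Lemma \ref{toric} would give $r=n$. Hence there is a large wall $F$. We have $m(F)\ge3$ and, since $(5/6)^4<1/2$,
$$4\log_2n(F)<4\log_2n-1\le r-1.$$
So the universal cover of every large wall is standard. Choose $F$ with $\tilde F$ of the form $Z(\cdot,\cdot)$, if this is possible. Write $\tilde F\cup\{0\}=V\red G_0$, where $G_0$ is $1$, $\CC^*$ or $SL_2$. The linear automorphisms contain a maximal torus, so we may assume that $T$ acts linearly on $V$, commuting with $G_0$.

For $y\in F$ with a lift $p\in V$, the action of $T_y$ on $G_0p$ gives a homomorphism $T_y\to G_0$. If $G_0=SL_2$, let $H_y$ be the identity component of its kernel. Otherwise put $H_y:=T_y$, and correct the action of $H_y$ on $V$ by this homomorphism. In both cases $H_y$ fixes $p$ and commutes with $G_0$. Its nonzero weights on $V$ are its nonzero weights on the tangent space of $F$.

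Call a flat $F'\subset F$ {\em linear} if $T_{F'}\subset H_y$ for $y\in F'$. It is then covered by $V^{T_{F'}}\red G_0$ minus the vertex. A flat which is not linear is covered in the same way by a reduction by $\CC^*$, so it is toric.

\begin{Claim}\label{linear}
Every linear wall $F'$ of $F$ lies in a small wall of $X$.
\end{Claim}

{\em Proof}. Suppose that all walls of $X$ containing $F'$ are large. If $G_0$ is abelian, they are all toric by the choice of $F$. The normal bundle of $F'$ in $X$ is then $N=\bigoplus_{a=1}^p(E_a\oplus E_a^*)$ with line bundles $E_a$.

If $G_0=SL_2$, then $F'$ is not toric. So each of these walls is a reduction by $SL_2$ in which $F'$ is linear, and $N$ splits in the same way with $E_a$ of rank $2$. Given three such bundles, pass to a wall of $F'$ whenever its torus splits one of them, and repeat. After at most three steps, Corollary \ref{flat} splits all three into line bundles. So $H^1(S^3N^*)_{-1}=0$ by Lemmas \ref{bog}(1) and \ref{van}(2).

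In both cases Lemma \ref{sym} gives $p\le2$. Hence $m(F)\le2$, a contradiction. $\square$
\vspace{0.2cm}

For $y\in F$, choose a basis among the weights of $H_y/T_F$ on $V$. The dual basis defines linear walls $F_1,F_2,\dots$ of $F$ through $y$. By Claim \ref{linear}, they lie in small walls $X_1,X_2,\dots$ of $X$. The torus $H_y$ is generated by $T_F$ and the $T_{X_i}$.

We now fix such a choice at a point $x\in F$ with $T$-stable ray. Then $\dim H_x/T_F\ge r-3$, and we keep $X_1,\dots,X_8$. If $G_0$ is abelian, we can choose $x$ and the basis so that $F_1$ is any prescribed wall of $F$.

For $i\ne j$, the component $Y$ of $F_i\cap F_j$ through $x$ has rank $r-3$. Let $Y'$ be a wall of $Y$ with general point $y$. By the description of $H_y$ above, condition (*) can fail at $Y'$ only if $H_y=T_Y$. This means that $Y$ is linear and $Y'$ is not. In that case replace $Y$ by $Y'$, which then satisfies (*). So Lemma \ref{small} applies: the $X_i$ are pairwise transversal at $x$, and each has a single pair of normal weights.

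Let $X_0$ be the component of $X_1\cap\dots\cap X_8$ through $x$. It has rank $\ge r-9$, and its normal bundle is
$$N=\bigoplus_{i=1}^8(E_i^+\oplus E_i^-),\qquad E_i^-=(E_i^+)^*.$$
A rational one-parameter subgroup $\lambda_i$ of $T_{X_i}$ has weight $\pm1$ on $E_i^\pm$, and weight $0$ on the other summands. We use the same letters for the fibres at $x$. Let $G$ be the Zariski closure of the holonomy group of $N$. It is connected and reductive.

For a subset $I\subset\{1,\dots,8\}$ with signs $\epsilon_i$, put
$$U_I:=\bigoplus_{i\in I}E_i^{\epsilon_i},\qquad\nu_I:=\xi-\sum_{i\in I}\epsilon_i\lambda_i,$$
where $\xi$ is the conical action. Let $X^I$ be the fixed locus of $\nu_I$ in $X$.

\begin{Claim}\label{inv}
There is an embedding of graded Poisson algebras $\CC[N]^G\to R$, inverse to taking leading terms along $X_0$. Each $E_i^+$ is an irreducible $G$-module. The weights of $\nu_I$ on $R$ are $\ge0$, and $X^I=U_I\git G$.
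\end{Claim}

{\em Proof}. The invariants of degree $d$ form $H^0(S^dN^*)_0$. The weights of $\lambda_1+\dots+\lambda_8$ on $S^dN^*$ and on $S^{d+1}N^*$ have different parity. So the first obstruction to extending an invariant vanishes. The others vanish by Lemma \ref{van}, and Lemma \ref{ext} gives an element of $R_d$. It is unique, since an element of $R_d$ vanishing to order $>d$ is zero. Leading terms of products and brackets are computed fibrewise, so we get the embedding.

If $E_i^+$ were reducible, it would have a non-scalar $T$-invariant parallel endomorphism. The corresponding element of $R_2^T=\mathrm{Lie}\,T$ would act trivially on $X_i$ without being a multiple of $\lambda_i$. This is impossible.

Let $f\in R_d$ be a $T$-eigenfunction vanishing to order $e\le d$ along $X_0$. Its $\nu_I$-weight is $\ge d-e$. It is zero exactly when $e=d$ and the leading term lies in $S^dU_I^*$. This proves the last assertion. $\square$

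\begin{Claim}\label{free}
If $v\in U_I$ is not null, its stabilizer in $G$ acts trivially on $E_j^\pm$ for $j\notin I$.
\end{Claim}

{\em Proof}. Let $y\in X^I-\{0\}$ be the image of $v$. No nonzero $\nu_I$-invariant function vanishes on $X_j$, as its leading term shows. Hence $y\in X_j$. Put $m:=m(X_j)$. There are $\hat T$-eigenfunctions $f_1,\dots,f_m$ of $\lambda_j$-weight $1$ and $g_1,\dots,g_m$ of $\lambda_j$-weight $-1$ such that the matrix $\{f_a,g_b\}(y)$ is invertible.

Both $\nu_I\pm\lambda_j$ are nonnegative on $R$, so these functions have $\nu_I$-weight $\ge1$. The bracket has weight $-2$, and functions of positive weight vanish at $y$. So they all have weight exactly $1$. By Claim \ref{inv}, they are invariants on $U_I\oplus E_j^\pm$ which are linear in the second summand. In other words, they are $G$-equivariant maps $f_a:U_I\to E_j^-$ and $g_b:U_I\to E_j^+$. Up to sign, $\{f_a,g_b\}(y)=\langle f_a(v),g_b(v)\rangle$. Thus the $f_a(v)$ form a basis of $E_j^-$, and the stabilizer of $v$ fixes them. $\square$

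\begin{Claim}\label{group}
Either $m(X_i)=1$ for all $i$, or $G=SL_2$ and at least seven of the $E_i^+$ are isomorphic to $\CC^2$.
\end{Claim}

{\em Proof}. Let $V_i^\pm\ne0$ be the spaces of $\lambda_i$-weight $\pm1$ in $V$. The fixed locus of $\nu_I$ in $V\red G_0$ is $(\bigoplus_{i\in I}V_i^{\epsilon_i})\git G_0$. If $|I|=2$, this is not a point for suitable signs; for $G_0=\CC^*$, choose them so that weights of both signs occur. Then $U_I$ has a non-null vector. By Claim \ref{free}, $G$ acts faithfully on every $E_i^+\oplus E_j^+$, $i\ne j$. By Claim \ref{free} again,
\vspace{0.1cm}

(**) $G$ acts freely on the non-null vectors of $U_I$ whenever $|I|\le6$.
\vspace{0.1cm}

We next bound the rank $d$ of $G$. Choose signs as above for $\{1,2\}$ and $\{3,4\}$, and take points $y\in X^{\{1,2\}}$ and $y'\in X^{\{3,4\}}$ in $F$. The limits under $\nu_{\{1,2\}}$ and $\nu_{\{3,4\}}$ give a map
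$$X^{\{1,2,3,4\}}\to X^{\{1,2\}}\times X^{\{3,4\}}.$$
If $v,v'$ lie over $y,y'$, its fibre over $(y,y')$ is $(Gv\times Gv')/G\cong G$ by (**). The torus $T_F$ acts on $N$ and normalizes $G$, so it induces inner automorphisms of $G$. Hence it acts on this fibre by left and right translations. Each of its fixed components is a translate of the centralizer of a torus, and has dimension $\ge d$. On the other hand, the same computation in $V\red G_0$ shows that $F$ meets the fibre in dimension $\dim G_0$. So $d\le3$.

Choose any weight $\chi_i$ of $E_i^+$ for each $i$. Suppose that $\sum_{i\in I}\epsilon_ic_i\chi_i=0$ with $c_i>0$ and $1\le|I|\le6$. Take unit vectors $v_i\in E_i^{\epsilon_i}$ of weight $\epsilon_i\chi_i$. The real moment map of $G$ vanishes at $\sum\sqrt{c_i}\,v_i$, so this vector is not null. By (**), any linearly dependent family of at most six $\chi_i$ generates the character lattice.

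We finish with the parity argument of \cite{BGM}. If $d\ge2$, map the lattice onto $(\mathbf{Z}/2)^2$ so as to kill $\chi_1,\dots,\chi_{d-2}$. At least seven weights remain, so three of them map into one line. With the first $d-2$, they are $d+1$ weights which do not generate the lattice. Hence $d\le1$.

If $G$ is a torus, the irreducible $E_i^+$ are lines. Otherwise $G$ is $SL_2$ or $PGL_2$. No weight is zero, and weights of different $E_i^+$ are coprime. So $G=SL_2$, all weights are odd, and at most one $E_i^+$ has the weight $3$. $\square$

\begin{Claim}\label{sl2}
In the second case of Claim \ref{group}, $X$ is one of the $Z(n,k)$.
\end{Claim}

{\em Proof}. We may assume that $\bigoplus_{i\le7}(E_i^+\oplus E_i^-)$ is $W_0:=\CC^2\otimes\CC^{14}$. By Claim \ref{inv}, its quadratic invariants give $\mathfrak{so}_{14}\subset R_2$, with Cartan subalgebra spanned by $\lambda_1,\dots,\lambda_7$. So $Spin_{14}$ acts on $X$.

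{\em Step 1: a minimal orbit in $X$.} Put $\nu:=\xi-\lambda_1-\lambda_2$. Its fixed locus is the line $(\CC^2\oplus\CC^2)\git SL_2$. Take $y\ne0$ on this line. On $\mathfrak{so}_{14}\subset R_2$ the weights of $\nu$ are $0,\dots,4$, and the weight $0$ part is a root space. Hence the moment map sends $y$ to a root vector. On $\Theta_y$ the weights lie in $[0,2]$, and $0$ and $2$ occur once. So the parts of $\mathfrak{so}_{14}$ of weights $3$ and $4$ fix $y$. The semisimple part of weight $2$ preserves the line, so it also fixes $y$. These span the Lie algebra of the stabilizer of the root vector, which is connected. Thus $O:=Spin_{14}\,y$ maps isomorphically onto the minimal nilpotent orbit.

The orbit $O$ is a closed $\CC^*$-stable symplectic submanifold of $X^\circ$. Consider the finite subgroup of $\nu$ preserving $\omega$. Its fixed component through $y$ is a surface, hence equals $\HH^*y$. Its fixed component in $O$ is symplectic and contains the ray of $y$. Therefore $\HH^*y\subset O$.

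{\em Step 2: the normal bundle.} We have $O=M/SL_2$, where $M\subset W_0$ is the space of pairs of vectors spanning an isotropic plane in $\CC^{14}$. This space is homogeneous under $Spin_{14}$. The stabilizer of a point over $y$ is generated, as a normal subgroup of itself, by $\lambda_3,\dots,\lambda_7$. For $3\le j\le7$ we saw in Claim \ref{free} that $y\in X_j$. So $\lambda_j$ has four nonzero weights on $\Theta_y$, and all four are tangent to $O$. Hence the stabilizer acts trivially on the normal space.

The normal bundle of $O$ is thus $N_O=M\times^{SL_2}W_1$ for a symplectic $SL_2$-module $W_1$. The conical weights on $W_1$ are integers. They are the weights of $\nu$ on the normal space, so they lie strictly between $0$ and $2$. Hence they equal $1$.

{\em Step 3: the formal neighborhood.} Put $W:=W_0\oplus W_1$ and $X':=W\red SL_2$. Then $O$ lies in $X'$ with the same $\CC^*$-equivariant symplectic normal bundle. By the Darboux--Weinstein theorem, the two formal neighborhoods are equivariantly isomorphic over invariant affine open subsets of $O$. The local isomorphisms differ by flows of Hamiltonians vanishing to order $\ge3$ along $O$. So the obstructions to gluing them lie in $H^1(O,S^iN_O^*)$, $i\ge3$.

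The closure $\bar M$ is a complete intersection, and $\bar M-M$ has codimension $\ge3$. Hence these groups vanish, and the formal neighborhoods are isomorphic. Lemma \ref{ext} gives a graded Poisson embedding $\CC[X']\to R$. It is surjective, because every element of
$$H^0(O,S^iN_O^*)=(\CC[\bar M]\otimes S^iW_1^*)^{SL_2}$$
is the leading term of a function on $X'$. So $X\cong X'$.

{\em Step 4: the module $W$} (cf. \cite{HKLS}). Let $g\in SL_2$ be diagonal of order $3$. Then $W^g\subset W_1$. Suppose that the real and complex moment maps of the diagonal torus vanish at some nonzero $v\in W^g$. Then those of $SL_2$ vanish at $v$, so $v$ gives a point $[v]\in X^\circ$ fixed by $Spin_{14}$.

Every $f\in\CC[W]^{SL_2}$ has $df_v|_{W_0}=0$, since $W_0^g=0$. If $f$ lies in a nontrivial isotypic component of $Spin_{14}$, it also vanishes on $W_1$. So $df_v=0$ and the bracket with $f$ vanishes at $[v]$. As $X^\circ$ is symplectic, the differential of $f$ on $X$ vanishes at $[v]$. Thus $Spin_{14}$ acts trivially on $\Theta_{[v]}$, hence on $X$. This is absurd.

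Therefore $W^g$ is zero or consists of one pair of nonzero weights. So $W$ has no zero weight, no weight $9$, and the weight $3$ at most once. This means that $W=(\CC^2)^{\oplus l}\oplus S^k\CC^2$ with $k\in\{1,3,5,7\}$. $\square$
\vspace{0.2cm}

We can now finish the proof of Theorem \ref{main}. Suppose that $X$ is not one of the $Z(n,k)$. Then the first case of Claim \ref{group} holds for every choice of $x$ and of the basis. So $F_1$ has complex codimension $2$ in $F$, and $G_0$ is abelian. Since $F_1$ can be any wall of $F$, every wall of $F$ lies in a wall $D$ of $X$ with $m(D)=1$. It then lies in exactly two walls of $X$. Lemma \ref{toric}(1) gives $m(F)=1$, whereas $F$ is large. This contradiction completes the induction. $\square$

\section{Contact structures}

The orbifold $\PP(X)$ carries a contact structure. When it is a contact Fano manifold, it is an adjoint variety, by the recent solution of the LeBrun--Salamon conjecture (\cite{OA}, \cite{HLW}). This settles the problem at the end of \cite{Na}, where the conical action is assumed to be free. Theorem \ref{main} puts no condition on the isotropy groups of the conical action, so it also covers the orbifold case.

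Some assumption is needed in Theorem \ref{main}. The minimal orbit closure of $E_8$ has $n=29$ and $r=8$, and it is not on our list. We do not know whether $4\log_2n$ can be replaced by an absolute constant, or whether the list is complete for large $n$ without any symmetry. In our proof the logarithm enters at a single point, namely in showing that large walls are standard.

\end{document}
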